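\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\swapnumbers

\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}

\numberwithin{Lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\oka}{\mathcal O}
\newcommand{\mer}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ga}{\mathfrak a}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Hilbert's Seventeenth Problem]{Hilbert's Seventeenth Problem and the real Nullstellensatz for global analytic functions}
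\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every nonnegative real analytic function on a connected manifold of dimension $n\geq1$, compact or not, is a sum of $2^{2n-1}$ squares of meromorphic functions. The real Nullstellensatz holds for finitely generated ideals of global analytic functions. Both results come from a bound on the cohomological dimension of the field of meromorphic functions on a Stein space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Quasi-analytic rings of functions are studied algebraically in the hope that the geometry of zero sets can be read off from identities in the ring. Two obstacles stand in the way. The first is local. Acquistapace, Broglia, Bronshtein, Nicoara and Zobin \cite{abbnz} showed that Weierstrass preparation is lost in every quasi-analytic Denjoy-Carleman class larger than the analytic one, and Belotto da Silva and Kiro \cite{bk} found such a class whose local rings are not Noetherian.

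\medskip
The second obstacle is global, and it is already present in the analytic class. The global Nullstellens\"atze of Acquistapace, Broglia and Nicoara \cite{abn} for Denjoy-Carleman functions, and of Acquistapace, Broglia and Fernando \cite{abf} for analytic functions, use the \L ojasiewicz radical, which is defined by inequalities. To turn these inequalities into identities one must solve Hilbert's Seventeenth Problem: is every nonnegative function a sum of squares in the field of fractions?

\medskip
For analytic germs the answer is positive by Risler \cite{risler}. For global analytic functions it is positive in dimension at most two (Bochnak-Risler \cite{br}, Jaworski \cite{jaw1}), when the zero set is discrete (Bochnak-Kucharz-Shiota \cite{bks}), and when the zero set is compact (Ruiz \cite{ruiz}, Jaworski \cite{jaw2}). Benoist \cite{bencompact} proved that $2^n$ squares suffice on a compact manifold of dimension $n$. As far as we know, the general case has remained open from $\R^3$ on, even if convergent infinite sums of squares are allowed; see the book \cite{book}.

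\medskip
The difficulty is one of uniformity. A zero set can have infinitely many components, with singularities of unbounded complexity, and the same can happen again inside each component. Indeed, Acquistapace, Broglia, Fernando and Ruiz \cite{abfr} showed that a positive answer on $\R^n$ forces a uniform bound on the number of squares. Our main result solves the problem in all dimensions.

\begin{Theorem}\label{h17}
Let $M$ be a connected real analytic manifold of dimension $n\geq 1$, and let $f\geq 0$ be a real analytic function on $M$. Put $s=2^{2n-1}$. There are real analytic functions $h\not\equiv0$ and $g_1,\dots,g_s$ on $M$ such that
$$h^2f=g_1^2+\dots+g_s^2.$$
\end{Theorem}

The real radical $\sqrt[\R]{\ga}$ of an ideal $\ga$ consists of the elements $g$ such that $g^{2m}+a_1^2+\dots+a_l^2\in\ga$ for some $m\geq1$ and some $a_i$. The ideal is \emph{real} if it equals its real radical.

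\begin{Theorem}\label{nss}
Let $\ga$ be a finitely generated ideal of real analytic functions on $M$. An analytic function $g$ vanishes on the zero set of $\ga$ if and only if for each $x\in M$ there is an analytic function $u$ on $M$ with $u(x)\neq0$ and $ug\in\sqrt[\R]{\ga}$. In particular, $\ga$ is the ideal of its zero set if and only if it is real.
\end{Theorem}

The factor $u$ is needed even on $\R$, where zeros can have unbounded multiplicities. Both theorems rest on a statement in complex geometry, in which $\cd_2$ denotes the Galois cohomological dimension at the prime $2$.

\begin{Theorem}\label{cd}
The field $\mer(S)$ of meromorphic functions on an irreducible Stein space $S$ of dimension $n\geq1$ satisfies $\cd_2\mer(S)\leq 2n-1$.
\end{Theorem}

For surfaces the exact value $2$ was found by Benoist \cite{bensurface}. For $n\geq3$ we know of no earlier finite bound. The proof extends a cohomology class across its polar set, one dimension at a time. A gluing theorem of Bhatt and Mathew \cite{bm}, valid without Noetherian hypotheses, moves each obstruction to an infinite product of complete local rings. Over such a product the required uniformity comes down to the isotropy of Pfister forms, which is preserved by ultraproducts.

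\medskip
Several ideas are borrowed. Bounding sums of analytic squares through cohomological dimension, and killing cohomology classes on finite covers, are the methods of \cite{benlocal,bencompact}. Section 3 is a form of the comparison between the \'etale cohomology of a Stein algebra and the singular cohomology of its space, which to our knowledge is due to Benoist \cite{benalgebra}. We prove what we need of it and claim no novelty for the statement. Absorbing the error of an approximate sum of squares into units goes back to \cite{bks}, and Lemma \ref{level} is an estimate of the kind proved by Mah\'e \cite{mahe}.

\medskip
We do not decide whether Pfister's bound $2^n$ holds in Theorem \ref{h17}. Our proofs use Stein complexifications, and nothing is claimed for the larger Denjoy-Carleman classes.

\medskip
Section 2 collects what is needed about Stein spaces, cohomology and sums of squares. Section 3 treats finite covers. Section 4 deduces Theorems \ref{h17} and \ref{nss} from Theorem \ref{cd}. The proof of Theorem \ref{cd} occupies Section 5, which does not depend on Section 4.

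\section{Preliminaries}

{\it Stein spaces and their rings of functions}. Manifolds and complex spaces are Hausdorff and second countable. Complex spaces are reduced and finite dimensional, and analytic subsets are closed. Cartan's Theorems A and B are used freely. For an irreducible Stein space $Y$, the field $\mer(Y)$ is the fraction field of $\oka(Y)$. We write $\m_x$ for the ideal of global functions vanishing at $x$.

\begin{Lemma}\label{local}
Let $Y$ be an irreducible Stein space of dimension $n$, let $R=\oka(Y)$, and let $x\in Y$.
\begin{enumerate}
\item The map $R_{\m_x}\to\oka_{Y,x}$ is faithfully flat. The ring $R_{\m_x}$ is Noetherian of dimension $n$, and it is regular if $x$ is a regular point.
\item If $\p$ is the ideal of an irreducible analytic subset $Z$ of dimension $d$, then $R_\p$ is Noetherian of dimension at most $n-d$, with residue field $\mer(Z)$.
\item Every prime $\q\subset\m_x$ is the ideal of an irreducible analytic subset.
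\end{enumerate}
\end{Lemma}

\begin{proof}
The relations among finitely many elements of $R$ form a coherent sheaf, which is generated by its global sections. This gives flatness. The map is local and $\m_x$ generates the maximal ideal of $\oka_{Y,x}$, so the rest of (1) follows. For (2), apply (1) to $Y$ and to $Z$ at a point of $Z$, noting that $\oka(Z)=R/\p$.

For (3), choose finitely many elements of $\q$ that generate $\q R_{\m_x}$. Let $\p_1,\dots,\p_l$ be the ideals of those irreducible components of their zero set that contain $x$. Each $\p_i$ contains $\q$. By (1) and the local Nullstellensatz, a power of $\p_1\cdots\p_l$ lies in $\q$. Hence $\q=\p_i$ for some $i$.
\end{proof}

\begin{Lemma}\label{crt}
With the same notation, let $(Z_j)$ be a locally finite family of distinct irreducible analytic subsets of dimension $d$, with ideals $\p_j$. Put $\Sigma=R\setminus\bigcup_j\p_j$, and let $m_j\geq1$ be arbitrary integers.
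\begin{enumerate}
\item The map $\Sigma^{-1}R\to\prod_j R_{\p_j}/\p_j^{m_j}R_{\p_j}$ is surjective.
\item Let $J$ be the ideal of global sections of a coherent ideal sheaf $\mathcal J$. If $a\in R$ lies in $JR_{\p_j}$ for every $j$, then $ba\in J$ for some $b\in\Sigma$.
\item There is a finitely generated ideal $I$ with zero set $\bigcup_jZ_j$ such that $I\subset\p_j^{m_j}R_{\p_j}$ for every $j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\I_j$ be the ideal sheaf of $Z_j$. By Lemma \ref{local}(1), the global sections of $\I_j^{m_j}$ lie in $\p_j^{m_j}R_{\p_j}$. The sheaf $\mathcal K=\bigcap_j\I_j^{m_j}$ is coherent.

(1) Let fractions $a_j/b_j\in R_{\p_j}$ be given. Choose a global section $c_j\notin\p_j$ of $\bigcap_{l\neq j}\I_l^{m_l}$. Its image in $\oka/\mathcal K$ is supported on $Z_j$. The sums $\sum c_ja_j$ and $\sum c_jb_j$ are therefore locally finite in $\oka/\mathcal K$, and they lift to $a,b\in R$. Then $b\in\Sigma$, and $a/b$ has the prescribed images.

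(2) The sections of the coherent sheaf $(\mathcal J:a)$ form a Fr\'echet space. Each $\p_j$ meets it in a proper closed subspace, and Baire's theorem provides $b$.

(3) By Baire's theorem, given countably many points outside $\bigcup Z_j$, some section of $\mathcal K$ vanishes at none of them. We can thus choose sections of $\mathcal K$ one after another, each lowering the dimension of the common zero set outside $\bigcup Z_j$. At most $n+1$ are needed.
\end{proof}

\begin{Definition}
A \emph{real Stein variety} is an irreducible analytic subset $Y$ of some $\C^N$ that is stable under complex conjugation. We put $Y(\R)=Y\cap\R^N$. We write $R(Y)$ for the ring of all $f\in\oka(Y)$ with $f(\bar z)=\overline{f(z)}$, and $K(Y)$ for its fraction field. Thus $\oka(Y)=R(Y)[i]$ and $\mer(Y)=K(Y)(i)$.
\end{Definition}

A field is \emph{real} if it can be ordered, that is, if $-1$ is not a sum of squares. A prime ideal is real exactly when its residue field is. See \cite{bcr} for basic real algebra.

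\begin{Remark}\label{realversion}
Lemmas \ref{local} and \ref{crt} also hold for $R=R(Y)$, with $K(Z)$ in place of $\mer(Z)$, when the sets and sheaves involved are stable under conjugation. The proofs are the same, since the sections of such a sheaf are spanned by invariant sections. In Lemma \ref{local}(3) we then take $\q$ real, so that it remains prime in $R[i]$. Its zero set is a real Stein variety.
\end{Remark}

{\it Cohomology and sums of squares}. All rings are commutative $\mathbb Q$-algebras. Unless otherwise indicated, cohomology has coefficients in $\Z/2$. It is \'etale for schemes, rings and fields, and singular for complex spaces. For a finitely generated ideal $I$ of a ring $P$, put $D(I)=\Spec P\setminus V(I)$, and let $H^r_I(P)$ be the cohomology with supports in $V(I)$. There is an exact sequence
$$H^{r-1}(P)\to H^{r-1}(D(I))\xrightarrow{\ \partial\ } H^r_I(P)\to H^r(P),$$
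and for $I'\subset I$ there is a natural map $H^r_I(P)\to H^r_{I'}(P)$. Besides excision and compatibility with filtered colimits of rings, we use four published results.

\begin{itemize}
\item[(A)] For a field $F$, the group $H^r(F)$ is generated by the symbols $(a_1)\cdots(a_r)$ with $a_i\in F^*$. Such a symbol vanishes if and only if the Pfister form $\bigotimes_i\langle1,-a_i\rangle$ is isotropic (Voevodsky \cite{voe}, Elman-Lam \cite{el}).

\item[(B)] If $(P,J)$ is a henselian pair, then $H^r(P)=H^r(P/J)$ (Gabber \cite{gabber}).

\item[(C)] If $A$ is a complete Noetherian local domain with residue field $k$ and fraction field $F$, then $\cd_2F\leq\dim A+\cd_2k$. This is the strictly henselian case \cite[Exp.~XVIII$_{\rm A}$]{ilo} combined with the Hochschild-Serre spectral sequence.

\item[(D)] Let $P\to Q$ be any ring map and $I\subset P$ a finitely generated ideal. If $P/I^l\to Q/I^lQ$ is bijective for all $l$, then $H^r_I(P)\to H^r_{IQ}(Q)$ is bijective for all $r$ (Bhatt-Mathew \cite[Theorems 5.4 and 6.4]{bm}).
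\end{itemize}

The next lemma is a well-known consequence of (A).

\begin{Lemma}\label{pfister}
If $\cd_2F(i)\leq e$, where $e\geq1$, then every sum of squares in the field $F$ is a sum of $2^e$ squares.
\end{Lemma}

\begin{proof}
If $i\in F$, every element is a sum of two squares. Otherwise, put $\rho=(-1)\in H^1(F)$. The exact sequence $H^r(F(i))\to H^r(F)\xrightarrow{\rho}H^{r+1}(F)$ shows that multiplication by $\rho$ is injective in degrees $r>e$. If $f\neq0$ is a sum of squares, then $\rho^m\cdot(f)=0$ for large $m$ by (A). Hence $\rho^e\cdot(f)=0$, and the sum of $2^e$ copies of $\langle1,-f\rangle$ is isotropic. So either the sum of $2^e$ squares is an isotropic form, which represents everything, or $f$ is a quotient of two nonzero sums of $2^e$ squares. By Pfister's theorem these sums form a multiplicative group.
\end{proof}

\begin{Lemma}\label{level}
Let $B$ be a Noetherian ring of dimension less than $c$. If $-1$ is a sum of $s$ squares in the residue field of every prime of $B$, then it is a sum of $c(s+1)$ squares in $B$.
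\end{Lemma}

\begin{proof}
We use induction on $c$, starting from the zero ring. Inverting all elements outside the minimal primes gives an Artinian ring, in which $-1$ is a sum of $s$ squares by Hensel's lemma. So $b^2+x_1^2+\dots+x_s^2=0$ in $B$, for some $b$ lying in no minimal prime. The induction hypothesis for $B/(b^2)$ gives $1+\tau=b^2y$, where $\tau$ is a sum of $(c-1)(s+1)$ squares. Writing $y=y_1^2-y_2^2$, we get $-1=\tau+\sum_l(x_ly_1)^2+(by_2)^2$.
\end{proof}

\section{Finite Covers of Stein Spaces}

Let $S$ be a connected normal Stein space of dimension $n$. We recall the classical description of the finite extensions $F$ of $\mer(S)$. Such a field is generated by an element whose minimal polynomial $p$ lies in $\oka(S)[t]$. The normalization $S_F$ of $\{p=0\}\subset S\times\C$ is a connected normal Stein space, finite over $S$. One has $\mer(S_F)=F$, and $\oka(S_F)$ is the integral closure of $\oka(S)$ in $F$. The construction is functorial. An automorphism of $F$ lying over an antiholomorphic involution of $S$ acts antiholomorphically on $S_F$.

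\begin{Lemma}\label{model}
Let $Y$ be a real Stein variety, and let $K'=K(Y)(t)$ be a real field, with $t$ integral over $R(Y)$. There is a real Stein variety $Y'\subset Y\times\C$, finite over $Y$, such that $K(Y')=K'$ and $t$ is the last coordinate.
\end{Lemma}

\begin{proof}
Let $S$ be the normalization of $Y$, let $F=K'(i)$, and let $\pi:S_F\to Y$ be the projection. The map $(\pi,t):S_F\to Y\times\C$ is holomorphic, finite, generically injective and compatible with conjugation. Take its image.
\end{proof}

Put $X_F=\Spec\oka(S_F)$. An \'etale $X_F$-scheme defines a space locally homeomorphic to $S_F$. This gives natural maps $H^k(X_F)\to H^k(S_F)$, and likewise in equivariant cohomology. By Hamm \cite{hamm}, each $S_F$ has the homotopy type of a CW complex of dimension at most $n$. Below, $F$ runs through the finite extensions inside a fixed algebraic closure of $\mer(S)$.

\begin{Lemma}\label{kill}
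For $k\geq1$ we have $\varinjlim_FH^k(X_F)=0$ and $\varinjlim_FH^k(S_F)=0$.
\end{Lemma}

\begin{proof}
The ring $\varinjlim\oka(S_F)$ is a normal domain with algebraically closed fraction field. Its local rings are strictly henselian. Its \'etale cohomology is therefore the Zariski cohomology of a constant sheaf on an irreducible space, which proves the first assertion.

The second is proved by descending induction on $k$. It is clear for $k>n$. It is also clear for $k=1$, where a class dies on the double cover it defines. Let $k\geq2$, and let $T_k$ be the Moore space obtained by attaching a $(k+1)$-cell to the $k$-sphere by a map of degree $2$. Let $\iota$ be the generator of $H^k(T_k)$.

We first find a quasi-affine algebraic manifold $V_k$ with the Oka property, and a continuous map $T_k\to V_k$, such that $\iota$ is a pullback from $V_k$. Homogeneous manifolds are Oka, and so are complements of algebraic sets of codimension at least two in $\C^N$ \cite[\S5.6]{forst}.

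\begin{itemize}
\item For odd $k$, take $V_k=SO_{k+2}(\C)/SO_k(\C)$. It retracts onto the unit tangent bundle of the $(k+1)$-sphere. So it is $(k-1)$-connected with $\pi_k=\Z/2$, and the generator of $\pi_k$ extends to $T_k$.

\item For $k=2$, take the space $V_2=GL_3(\C)/O_3(\C)=\C^6\setminus\{\det=0\}$ of invertible symmetric matrices. Here $\pi_2(V_2)\cong\pi_1(O_3)=\Z/2$. The generator extends to $T_2$, and it is detected by the class $w_2$ of the bundle $GL_3(\C)\to V_2$.

\item For $k=2+2m$ with $m\geq1$, take $V_k=\C^{6+m}\setminus(\{\det=0\}\times\{0\})$. This has the homotopy type of the join of $V_2$ with a $(2m-1)$-sphere, which is the $2m$-fold suspension of $V_2$. Suspend the map $T_2\to V_2$.
\end{itemize}

Now let $\xi\in H^k(S_F)$, viewed as a map to $K(\Z/2,k)$. The space $T_k$ is simply connected, and its homotopy groups are finite $2$-groups by Serre's theorem. The successive obstructions to lifting $\xi$ through the Postnikov tower of $T_k$ lie in $H^{j+1}(S_F,\pi_j(T_k))$ with $k<j<n$. By the induction hypothesis and a filtration of the coefficients, each of them dies when $F$ is enlarged. So we may assume that $\xi$ is a pullback from $T_k$, hence from $V_k$.

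By the Oka principle \cite[Theorem 5.4.4]{forst}, the continuous map $S_F\to V_k$ is homotopic to a holomorphic one. The latter defines a morphism $X_F\to V_k$, because finitely many holomorphic functions without common zeros generate the unit ideal. By Artin's comparison theorem, the singular cohomology of $V_k$ equals its \'etale cohomology. Thus $\xi$ comes from $H^k(X_F)$, and it dies by the first assertion.
\end{proof}

\begin{Proposition}\label{unram}
Let $S$ be a connected normal Stein space of dimension $n$.
\begin{enumerate}
\item For $r>n$, the map $H^r(\oka(S))\to H^r(\mer(S))$ is zero.
\item If $\sigma$ is an antiholomorphic involution of $S$ without fixed points, then the fixed field $\mer(S)^\sigma$ is not real.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $K=\mer(S)$ in case (1) and $K=\mer(S)^\sigma$ in case (2). Let $F\supset\mer(S)$ run through the finite Galois extensions of $K$, and write $G=\Gal(F/K)$. By Lemma \ref{kill}, the spectral sequences $H^a(G,H^b(S_F))\Rightarrow H_G^{a+b}(S_F)$ give in the limit an isomorphism
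\begin{equation}\label{equiv}
H^r(K)=\varinjlim H^r(G)\xrightarrow{\ \sim\ }\varinjlim H^r_G(S_F).
\end{equation}

(1) In the same way, $\varinjlim H^r(G)\to\varinjlim H^r_G(X_F)$ is bijective. Hence so is $\varinjlim H^r_G(X_F)\to\varinjlim H^r_G(S_F)$. The map $H^r(\oka(S))\to H^r_G(S_F)$ factors through $H^r(S)=0$. So every class of $H^r(\oka(S))$ vanishes in some $H^r_G(X_F)$, and therefore in $H^r_G(\Spec F)=H^r(K)$.

(2) Let $\Gamma=\{1,\sigma\}$. The class $\rho=(-1)\in H^1(K)$ comes from $H^1(\Gamma)$. The image of $\rho^{2n+1}$ under \eqref{equiv} thus comes from $H^{2n+1}_\Gamma(S)=H^{2n+1}(S/\Gamma)=0$. So $\rho^{2n+1}=0$, whereas no power of $\rho$ vanishes over a real closed field.
\end{proof}

\section{Sums of Squares and the Real Nullstellensatz}

In this section we assume Theorem \ref{cd}. A subset of an irreducible space is \emph{Zariski dense} if no proper analytic subset contains it. Everything will follow from the next statement, which is a global Artin-Lang theorem.

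\begin{Theorem}\label{al}
Let $Y$ be a real Stein variety. If the field $K(Y)$ is real, then $Y(\R)$ is Zariski dense in $Y$.
\end{Theorem}

For any real Stein variety $Y\subset\C^N$, let $Z$ be the smallest analytic subset containing $Y(\R)$. By minimality, the real points are Zariski dense in each irreducible component of $Z$. Each component is therefore a real Stein variety.

\begin{Lemma}\label{arc}
Let $\dim Z=d\geq0$, and suppose that Theorem \ref{al} holds in dimension $d$. Let $\p\subset R(Y)$ be the ideal of a component $Z_1$ of $Z$ of dimension $d$, and let $(A,\m)$ be the completion of $R(Y)_\p$. Then no prime of $A$ other than $\m$ is real.
\end{Lemma}

\begin{proof}
Put $k=K(Z_1)$ and $\E=R(\C^N)$, and let $\mathfrak P\subset\E$ be the ideal of $Z_1$. Split the coordinates as $z=(z',z'')$ so that $z'\in\C^d$ is a coordinate system on $Z_1$ at some regular point. Taylor expansion in $z''$ defines a homomorphism
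$$\tau:\E_{\mathfrak P}\to k[[X_1,\dots,X_{N-d}]],\qquad \tau(F)=\sum_\alpha\frac{(\partial_{z''}^\alpha F)|_{Z_1}}{\alpha!}X^\alpha.$$
It is bijective on residue fields, and $\tau(\mathfrak P)$ generates the maximal ideal by the choice of $z'$. Since $\E_{\mathfrak P}$ is regular of dimension at most $N-d$, the map $\tau$ identifies its completion with $k[[X]]$. Thus $A$ is a quotient of $k[[X]]$.

Suppose that $\mathfrak Q\neq\m$ is a real prime of $A$. Put $B=A/\mathfrak Q$ and order the fraction field of $B$. The convex hull of $B$ in this field is a valuation ring with real residue field. It dominates $B$, since the elements of $1+\m$ are squares and so $|a|<1$ for $a\in\m B$. Its center on a resolution of singularities of $\Spec B$ \cite{hir} is thus a point of the closed fiber with real residue field. This fiber is of finite type over $k$. By the algebraic Artin-Lang theorem it has a closed point whose residue field $k'$ is real.

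The field $k'$ is finite over $k$. The completed local ring of the resolution at this point is a power series ring $k'[[u]]$, which contains $B$ as a $k$-subalgebra. Restricting to a general line $u=\lambda t$, we obtain a local $k$-homomorphism
$$\gamma:k[[X]]\to A\to k'[[t]]$$
that does not annihilate the maximal ideal.

The kernel $\q$ of $\gamma\tau$ on $\E$ is a real prime strictly contained in $\mathfrak P$. By Remark \ref{realversion}, it is the ideal of a real Stein variety $W$ with $Z_1\subsetneq W\subset Y$. In particular $\dim W>d$, so $W\not\subset Z$. Let $\nu=N-\dim W$. Choose $F_1,\dots,F_\nu\in\q$ whose Jacobian matrix has a $\nu\times\nu$ minor $\Delta\notin\q$. Then $W$ is an irreducible component of $\{F_1=\dots=F_\nu=0\}$. Choose $H\in\E\setminus\q$ vanishing on all the other components and on $Z$. Let $m$ bound the orders in $t$ of the nonzero series $\gamma\tau(\Delta)$ and $\gamma\tau(H)$.

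By Lemma \ref{model}, $k'=K(Z')$ for a real Stein variety $Z'$ finite over $Z_1$. By hypothesis, $Z'(\R)$ is Zariski dense. The coefficients of $\gamma(X)$ up to degree $3m$ are meromorphic functions on $Z'$. Evaluate them at a real point where their denominators do not vanish, and where the leading coefficients of $\gamma\tau(\Delta)$ and $\gamma\tau(H)$ do not vanish either. This gives a real polynomial map $\gamma_0(t)$. If $x\in Z_1(\R)$ is the image of the chosen point, the arc $z(t)=x+(0,\gamma_0(t))$ in $\R^N$ satisfies
$$F_l(z(t))=O(t^{3m+1}),\qquad \operatorname{ord}\Delta(z(t))\leq m,\qquad \operatorname{ord}H(z(t))\leq m.$$
Each $F_l(z(t))$ is divisible by $\Delta(z(t))^2t^{m+1}$. Tougeron's form of Hensel's lemma \cite[Ch.~III, \S3]{toug} then gives a real analytic arc $\tilde z(t)\equiv z(t)\bmod t^{m+1}$ on which all the $F_l$ vanish. For small $t\neq0$ we have $H(\tilde z(t))\neq0$. So $\tilde z(t)$ is a real point of $W\setminus Z$, which contradicts $Y(\R)\subset Z$.
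\end{proof}

\begin{proof}[Proof of Theorem \ref{al}]
Put $n=\dim Y$ and $d=\dim Z$, with $d=-1$ if $Z$ is empty. We show that $K(Y)$ is not real if $d<n$. We use induction on $n$ and, for fixed $n$, on $d$. If $d=-1$, apply Proposition \ref{unram}(2) to the normalization of $Y$.

Let $0\leq d<n$ and $R=R(Y)$. Let $Z_j$ be the components of $Z$ of dimension $d$, with ideals $\p_j$. Put $\Sigma=R\setminus\bigcup\p_j$, and let $(A_j,\m_j)$ be the completion of $R_{\p_j}$.

Let $F$ be the residue field of a nonmaximal prime of $A_j$. It is not real, by Lemma \ref{arc}. The complete local ring $A_j[i]$ has residue field $\mer(Z_j)$, so (C) and Theorem \ref{cd} give $\cd_2F(i)\leq(n-d)+2d\leq2n$. By Lemma \ref{pfister}, $-1$ is a sum of $4^n$ squares in $F$.

Choose $y_1,\dots,y_n$ generating an $\m_j$-primary ideal. Apply Lemma \ref{level} to each ring $A_j[1/y_l]$, clear denominators, and add the $n$ resulting identities. We obtain $w_j=(w_{j1},\dots,w_{jL})\in A_j^L$ and an integer $\mu_j$ with
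$$\sum_{l=1}^Lw_{jl}^2=0,\qquad \m_j^{\mu_j}\subset(w_{j1},\dots,w_{jL}).$$
The length $L=n(n(4^n+1)+1)$ does not depend on $j$.

By Lemma \ref{crt}(1), there is $v\in(\Sigma^{-1}R)^L$ with $v\equiv w_j\bmod\m_j^{\mu_j+1}$ for every $j$. Write $(v)$ for the ideal generated by the entries of $v$. By Nakayama's lemma, $v$ and $w_j$ generate the same ideal of $A_j$. In particular $v\neq0$. Moreover, $\sum_l v_l^2=\sum_l(v_l-w_{jl})(v_l+w_{jl})$ lies in $\m_j(v)^2$. By faithful flatness,
\begin{equation}\label{almost}
\sum_lv_l^2\in\p_j(v)^2R_{\p_j}\quad\text{for every }j.
\end{equation}
Multiplying $v$ by a common denominator preserves \eqref{almost}, so we may assume $v\in R^L$.

Let $\I$ be the ideal sheaf of $Z$. Its invariant global sections generate $\p_jR_{\p_j}$ for each $j$. Apply Lemma \ref{crt}(2) to the sheaf $\I\cdot(v)^2$, and Theorem B to the surjection $\I^{\oplus L^2}\to\I\cdot(v)^2$. We get
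$$b\sum_lv_l^2=\sum_{l,l'}e_{ll'}v_lv_{l'},$$
where $b\in\Sigma$ and the functions $e_{ll'}=e_{l'l}\in R$ vanish on $Z$. The symmetric matrix $E=(b^2\delta_{ll'}-be_{ll'})$ therefore satisfies $v^{\mathsf T}Ev=0$. Its leading principal minors $\Delta_l$ restrict to $b^{2l}$ on $Z$, so none of them is zero.

Suppose that $K(Y)$ has an ordering. Since $E$ is isotropic, Sylvester's criterion shows that some $\Delta_l$ is negative in this ordering. Then $K(Y)(\sqrt{-\Delta_l})$ is real. Let $Y'$ be the corresponding variety of Lemma \ref{model}. A real point of $Y'$ lies over a point $x\in Y(\R)\subset Z$ with $b(x)^{2l}=\Delta_l(x)\leq0$. Thus $Y'(\R)$ lies over $Z\cap\{b=0\}$, which has dimension less than $d$. As $Y'$ is finite over $Y$ and has dimension $n$, this contradicts the induction hypothesis on $d$.
\end{proof}

\begin{Theorem}\label{stein17}
Let $Y$ be a real Stein variety of dimension $n\geq1$. If $f\in R(Y)$ is nonnegative on $Y(\R)$, then it is a sum of $2^{2n-1}$ squares in $K(Y)$.
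\end{Theorem}

\begin{proof}
Suppose that $f$ is negative in some ordering of $K(Y)$. Then $K(Y)(t)$, with $t=\sqrt{-f}$, is real. By Lemma \ref{model} and Theorem \ref{al}, the corresponding variety has a real point with $t\neq0$. There $f=-t^2<0$, which is impossible. By Artin's criterion $f$ is a sum of squares. Theorem \ref{cd} and Lemma \ref{pfister} bound their number.
\end{proof}

\begin{Remark}
Theorem \ref{stein17} allows singularities and does not shrink $Y$. For $Y=\C^n$ it says that an entire function that is nonnegative on $\R^n$ has a representation as in Theorem \ref{h17} with $h$ and the $g_l$ entire.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{h17}]
By Grauert \cite{grauert}, $M$ has a basis of Stein neighborhoods in its complexification. Hence any finite set of analytic functions on $M$ extends to a connected Stein manifold $Y$ with an antiholomorphic involution $\sigma$ whose fixed set is $M$. Take a closed holomorphic embedding of $Y$ into an affine space, and replace each component $\phi$ by the pair
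$$\tfrac12(\phi+\overline{\phi\circ\sigma}),\qquad \tfrac1{2i}(\phi-\overline{\phi\circ\sigma}).$$
This realizes $Y$ as a real Stein variety with $Y(\R)=M$. Apply Theorem \ref{stein17} and restrict to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nss}]
The stated condition clearly forces $g$ to vanish on the zero set of $\ga$. Conversely, suppose that $g$ vanishes there. Choose $Y$ as above so that $g$ and the generators of $\ga$ belong to $R=R(Y)$. Let $\mathfrak b\subset R$ be the ideal of these generators, and fix $x\in M$.

A real prime $\q$ with $\mathfrak b\subset\q\subset\m_x$ is the ideal of a real Stein variety $W$ whose field $K(W)$ is real. The set $W(\R)$ lies in the zero set of $\ga$, and it is Zariski dense in $W$ by Theorem \ref{al}. Hence $g\in\q$. The real radical of an ideal is the intersection of the real primes containing it, so $g$ lies in the real radical of $\mathfrak bR_{\m_x}$. Clearing denominators gives $u$.

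If $\ga$ is real, it follows that $g$ lies in the ideal generated by $\ga$ at every point of $M$. The real analytic Theorem B then gives $g\in\ga$. Finally, the ideal of any subset of $M$ is real.
\end{proof}

\section{A Bound for the Cohomological Dimension}

It remains to prove Theorem \ref{cd}. The first two steps concern infinite products of local rings.

Say that a ring $P$ is \emph{of type $(c,e)$} if $P=\prod_jA_j$, where each $(A_j,\m_j)$ is a henselian Noetherian local ring of dimension at most $c$, and the residue field of every prime of every $A_j$ has $\cd_2\leq e$. A finitely generated ideal $I\subset P$ is the product of its components $I_j$. Consequently
\begin{equation}\label{prod}
P/I^l=\prod_jA_j/I_j^l\quad\text{for all }l.
\end{equation}
We write $\delta(I)=\sup_j\dim A_j/I_j$. This is not the Krull dimension of $P/I$, which can be infinite even when $\delta(I)=0$.

\medskip
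\noindent{\bf Step 1.} {\sl If $P$ is of type $(c,e)$, then $H^r(P)=0$ for $r>e$.}

\begin{proof}
A product of henselian pairs is henselian. By (B), $H^r(P)=H^r(\prod_jk_j)$, where $k_j=A_j/\m_j$. The spectrum of $\prod k_j$ is a profinite space, and its local rings are the ultraproducts $k^*$ of the $k_j$.

By (A), every $r$-fold Pfister form over every $k_j$ is isotropic. The same then holds over $k^*$, and (A) gives $H^r(k^*)=0$. So each class in $H^r(\prod k_j)$ vanishes near every point of the spectrum. It therefore vanishes on the pieces of a finite partition into open and closed sets, and it is zero.
\end{proof}

\noindent{\bf Step 2.} {\sl Let $P$ be of type $(c,e)$ and let $r>e+c$. Let $I$ be a finitely generated ideal with $\delta(I)\leq0$, and let $\eta\in H^r_I(P)$. Then $\eta$ maps to zero in $H^r_J(P)$ for some finitely generated $J\subset I$ with $\delta(J)\leq0$.}

\begin{proof}
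We use induction on $c$. By Step 1, $\eta=\partial\xi$ for some $\xi\in H^{r-1}(D(I))$. It suffices to find a finitely generated $J\subset I$ with $\delta(J)\leq0$ and $\xi|_{D(J)}=0$. The ideal $J=0$ satisfies $\xi|_{D(J)}=0$ and $\delta(J)\leq c$, which settles the case $c=0$. In general, suppose that $J\subset I$ satisfies $\xi|_{D(J)}=0$ and $\delta(J)=d\geq1$. We shall lower $d$.

For each $j$, let $\Pi_j$ be the finite set of primes $\p\supset J_j$ with $\dim A_j/\p=d$. These primes are minimal over $J_j$. Put
$$\Sigma_j=A_j\setminus\bigcup_{\p\in\Pi_j}\p,\qquad\Sigma=\prod_j\Sigma_j,\qquad Q=\prod_j\prod_{\p\in\Pi_j}(A_j)_\p^h,$$
where $h$ denotes henselization. The factors of $Q$ have dimension at most $c-d$. The residue fields of their primes are algebraic over residue fields of primes of the $A_j$. So $Q$ is of type $(c-1,e)$, and $\delta(JQ)\leq0$.

We have $\Sigma^{-1}P=\prod_j\Sigma_j^{-1}A_j$. The ring $\Sigma_j^{-1}(A_j/J_j^l)$ is Artinian, and so it is the product of its localizations at the primes of $\Pi_j$. By \eqref{prod}, the map $\Sigma^{-1}P\to Q$ is thus bijective modulo every power of $J$. Now (D) gives
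\begin{equation}\label{glue}
\varinjlim_{b\in\Sigma}H^{r-1}_J(P[1/b])\xrightarrow{\ \sim\ }H^{r-1}_{JQ}(Q).
\end{equation}
Since $d\geq1$, no prime of $\Pi_j$ contains $I_j$. By prime avoidance $\Sigma$ meets $I$, so the limit can be taken over $b\in\Sigma\cap I$. For such $b$ we have $D(b)\subset D(I)$.

As $\xi$ vanishes on $D(J)$, it lifts to a class $\zeta$ on $D(I)$ with supports in $V(J)\cap D(I)$. Let $\zeta_Q$ be its image in $H^{r-1}_{JQ}(Q)$. We have $r-1>e+(c-1)$. By induction, $\zeta_Q$ dies in $H^{r-1}_{J''}(Q)$ for some finitely generated $J''\subset JQ$ with $\delta(J'')\leq0$.

Replace each generator $(x_j)_j$ of $J$ by $(x_j^{m_j})_j$. Each $\Pi_j$ is finite, so the $m_j\geq1$ can be chosen such that the resulting ideal $J'\subset J$ satisfies $J'Q\subset J''$. The ideals $J_j$ and $J_j'$ have the same radical. Hence \eqref{glue} also holds for $J'$, with the same $\Sigma$ and $Q$. It follows that $\zeta$ dies in $H^{r-1}_{J'}(P[1/b])$ for some $b\in\Sigma\cap I$.

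Put $J_1=J'+(b)\subset I$. Then $V(J')\cap D(J_1)\subset D(b)$. By excision, $\zeta$ dies in the cohomology of $D(J_1)$ with supports in $V(J')\cap D(J_1)$. So $\xi|_{D(J_1)}=0$, and $\delta(J_1)\leq d-1$ by the definition of $\Sigma$.
\end{proof}

We now prove Theorem \ref{cd} by induction on $n$. We may assume that $\cd_2\mer(Z)\leq2d$ for every irreducible Stein space $Z$ of dimension $d<n$, the case $d=0$ being trivial. Let $S$ be a connected normal Stein space of dimension $n$, put $R=\oka(S)$, and let $r\geq2n$.

\medskip
\noindent{\bf Step 3.} {\sl Let $I\subset R$ be a finitely generated ideal whose zero set has dimension $d$, with $0\leq d<n$, and let $\xi\in H^r(D(I))$. There are a finitely generated ideal $I_1$, whose zero set has dimension less than $d$, and a class $\xi_1\in H^r(D(I_1))$ with the same image as $\xi$ in $H^r(\mer(S))$.}

\begin{proof}
Let $Z_j$ be the $d$-dimensional components of the zero set of $I$, with ideals $\p_j$. Put
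$$\Sigma=R\setminus\bigcup_j\p_j,\qquad Q=\prod_j\widehat{R_{\p_j}}.$$
By Lemma \ref{local}(2), result (C) and the induction hypothesis, $Q$ is of type $(c,e)$ with $c=n-d$ and $e=(n-d)+2d$. Note that $e+c=2n<r+1$.

Apply Lemma \ref{local}(1) and the local Nullstellensatz at a point of $Z_j$ lying on no other component. This shows that $IR_{\p_j}$ contains a power of $\p_j$, so $\delta(IQ)\leq0$. The map
$$\Sigma^{-1}(R/I^l)\longrightarrow Q/I^lQ=\prod_jR_{\p_j}/I^lR_{\p_j}$$
is surjective by Lemma \ref{crt}(1). It is injective by Lemma \ref{crt}(2), since $I^l$ is the ideal of global sections of $I^l\oka_S$. So (D) gives
\begin{equation}\label{glue2}
\varinjlim_{b\in\Sigma}H^{r+1}_I(R[1/b])\xrightarrow{\ \sim\ }H^{r+1}_{IQ}(Q).
\end{equation}

By Step 2, the image of $\partial\xi$ in $H^{r+1}_{IQ}(Q)$ dies in $H^{r+1}_J(Q)$ for some finitely generated $J\subset IQ$ with $\delta(J)\leq0$. Choose $m_j$ with $\p_j^{m_j}\subset J_j$. Let $I'$ be the product of $I$ with the ideal given by Lemma \ref{crt}(3). Then $I'\subset I$ and $I'Q\subset J$, and $I'$ has the same zero set in $S$ as $I$. So \eqref{glue2} also holds for $I'$, with the same $\Sigma$ and $Q$. Hence $\partial\xi$ dies in $H^{r+1}_{I'}(R[1/b])$ for some $b\in\Sigma$.

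Put $I_1=I'+(b)$. Its zero set has dimension less than $d$. Since $D(I_1)=D(I')\cup D(b)$, excision gives an exact sequence
$$H^r(D(I_1))\to H^r(D(I'))\to H^{r+1}_{I'}(R[1/b]).$$
Thus $\xi|_{D(I')}$ extends to a class $\xi_1$ on $D(I_1)$. As $I'\neq0$, the classes $\xi$ and $\xi_1$ agree at the generic point.
\end{proof}

\noindent{\bf Step 4.} {\sl We have $\cd_2\mer(S)\leq2n-1$.}

\begin{proof}
Every class in $H^r(\mer(S))$ comes from $D(a)$ for some nonzero $a\in R$. After at most $n$ applications of Step 3, it comes from $D(I)$ for a finitely generated ideal $I$ without zeros. Then $I=R$. So the class comes from $H^r(R)$, and it vanishes by Proposition \ref{unram}(1).

The same argument applies to each $S_F$. Hence $H^{2n}(F)=0$ for every finite extension $F$ of $\mer(S)$. Passing to the limit, $H^{2n}$ vanishes for a Sylow $2$-subgroup of the absolute Galois group of $\mer(S)$, which is equivalent to the asserted bound.
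\end{proof}

An irreducible Stein space has the same meromorphic functions as its normalization, which is again Stein. Theorem \ref{cd} follows, and with it Theorems \ref{h17} and \ref{nss}.

\end{document}
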